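\documentclass[reqno]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\p}{\partial}
\newcommand{\Ds}{(-\Delta)^{s}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\area}{\operatorname{area}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\angles}[1]{\langle #1\rangle}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Finite index solutions in $\R^3$]{Rigidity of finite Morse index solutions for the fractional Allen--Cahn equation in $\R^3$}
\author{Claude}
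\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $s\in(\frac12,1)$, we prove that a bounded solution of the fractional Allen--Cahn equation in $\R^3$ with finite Morse index and quadratic energy growth is one-dimensional. No symmetry or asymptotic behavior is assumed. The statement is false for $s=1$, where minimal surfaces of finite total curvature produce many such solutions. In particular, the catenoidal solutions of Chan, Liu and Wei have infinite Morse index.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{The Allen--Cahn equation}

We study bounded solutions of
\begin{equation}\label{eq:AC}
\Ds u+f(u)=0\quad\text{in }\R^n,
\end{equation}
where $f(u)=u^3-u=W'(u)$ and $W(u)=\frac14(1-u^2)^2$. The second variation of the energy at $u$ is
\[
Q(\varphi)=\int_{\R^n}\left(\varphi\Ds\varphi+f'(u)\varphi^2\right)dx .
\]
The \emph{Morse index} of $u$ is the supremum of the dimensions of the subspaces of $C_c^\infty(\R^n)$ on which $Q$ is negative definite. We call $u$ \emph{stable} if its index is zero, and \emph{stable outside a compact set} if $Q(\varphi)\geq0$ for all $\varphi$ supported outside some fixed ball. The model solutions are the constants $\pm1$ and the \emph{layers} $w(e\cdot x+b)$, $|e|=1$. Here $w$ is the increasing solution on the line with limits $\pm1$. It is unique up to translations and satisfies $w'>0$ \cite{CS2}.

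\medskip

For $s=1$, De Giorgi conjectured that monotone solutions are layers if $n\leq8$. This was proved for $n=2,3$ in \cite{GG,AC}, and by Savin \cite{Sa} for $n\leq8$ under an assumption on the limits. It fails for $n\geq9$ \cite{dPKW9}. Stable solutions in $\R^3$ were recently shown to be one-dimensional in \cite{CFFFS,LLWWWW}, and the same result up to dimension seven is the subject of the preprint \cite{OAI}.

\medskip

The natural class beyond stable solutions is that of finite Morse index, since it contains the limits of min-max constructions. For $s=1$ and $n=3$ this class is large. Del Pino, Kowalczyk and Wei \cite{dPKW} attached solutions to non-degenerate embedded minimal surfaces of finite total curvature, such as the catenoid and the Costa--Hoffman--Meeks surfaces. These solutions have quadratic energy growth and finite Morse index. Rigidity returns in $\R^4$, where Florit-Simon \cite{F} proved that finite index solutions with bounded energy density are one-dimensional. In the plane, finite index implies finitely many ends, by Wang and Wei \cite{WW}.

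\subsection{The fractional case and non-local minimal surfaces}

For $s<\frac12$, the interfaces of \eqref{eq:AC} behave at large scales like the non-local minimal surfaces of \cite{CRS}. Cabr\'e, Cinti and Serra \cite{CCS} reduced the classification of stable solutions to that of stable non-local minimal cones. Caselli, Florit-Simon and Serra \cite{CFS} extended this theory to finite index. The cones are known to be flat for $s$ close to $\frac12$ and $3\leq n\leq7$ (see \cite{CDSV,DSTV} and the references therein), and for $s$ close to $0$ and $n=3$ \cite{T}. At $s=\frac12$, stable solutions in $\R^3$ are one-dimensional by Figalli and Serra \cite{FS}.

\medskip

For $s>\frac12$ the limiting interfaces are classical minimal surfaces \cite{SV}, so one might expect the picture of \cite{dPKW} to persist. Chan, Liu and Wei \cite{CLW} carried out the construction for the catenoid. They found that the two ends of their solutions separate like $r^{2/(2s+1)}$ instead of $\log r$, and they showed that these solutions are unstable. This leaves two questions. What is the Morse index of these solutions? Which minimal surfaces in $\R^3$ give rise to solutions of finite index? We know of no earlier classification of finite index solutions for $\frac12<s<1$.

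\subsection{A brief description}

Formally, the distance $h$ between two nearly flat ends solves $\Delta h=ch^{-2s}$ in an exterior domain of $\R^2$; see \cite{CLW}, and \cite{DdPW,CDSV} for the analogous equation for non-local minimal surfaces. Hence $h$ grows like $r^{2/(2s+1)}$, and the potential $h^{-1-2s}$ of the linearized equation is of order $r^{-2}$. In the plane such a potential creates infinitely many negative directions. We show that this obstruction applies to every solution with the natural energy growth.

\begin{thm}\label{thm:main}
Let $\frac12<s<1$, and let $u$ be a bounded solution of \eqref{eq:AC} in $\R^3$ such that, for some $\Lambda>0$,
\begin{equation}\label{eq:growth}
\int_{B_R}W(u)\,dx\leq\Lambda R^2\quad\text{for all }R\geq1 .
\end{equation}
If $u$ has finite Morse index, or is stable outside a compact set, then $u\equiv\pm1$ or $u$ is a layer.
\end{thm}

Thus none of the non-planar finite index solutions of \cite{dPKW} has a finite index counterpart with the same energy growth, however close $s\in(\frac12,1)$ is to $1$. The solutions of \cite{CLW} satisfy \eqref{eq:growth} (see Section 7 there), so we also answer the first question.

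\begin{cor}
The catenoidal solutions of \cite{CLW} have infinite Morse index, and they are unstable outside every compact set.
\end{cor}

The general plan, to find the ends and then show that their interaction is unstable, is that of \cite{WW,F}. Those works rely on second order estimates for the transition layers. We use no expansion of that kind, and we never derive the equation for $h$. Instead, we show that the interface has finite total curvature, and we prove the following two incompatible statements. If there are two ends, their distance cannot be $o(r^{2/(2s+1)})$. On the other hand, every end stays within $o(r^{2/(2s+1)})$ of one fixed plane.

The second statement comes from a harmonic approximation. The compactness it needs is obtained by testing $Q$ with $|T\nabla u|$, where $T$ shrinks the normal direction by a factor equal to the flatness of the interface. For $T$ the identity this is a non-local form of the Sternberg--Zumbrun inequality \cite{SZ}, related to those in \cite{CSV,CCS,FS}. For $T$ a projection it corresponds to the tilt function used by Schoen and Simon \cite{SS}.

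\begin{remark}
We do not remove the hypothesis \eqref{eq:growth}. It holds for the layers and for the solutions of \cite{CLW}, and it is the analogue of the energy density bound in \cite{F}. We make no claim for $n\geq4$ or for $s\leq\frac12$.
\end{remark}

Section \ref{sec:outline} states the main steps. Section \ref{sec:curv} bounds the total curvature, and Section \ref{sec:ends} describes the ends. Sections \ref{sec:compact} and \ref{sec:reduced} contain the harmonic approximation, which is applied in Section \ref{sec:decay}. The proof is completed in Section \ref{sec:rigid}.

\section{Outline of the proof}\label{sec:outline}

\subsection{Notations}

From now on $n=3$ and $u$ is as in Theorem \ref{thm:main}. Then $|u|\leq1$ and all derivatives of $u$ are bounded (see \cite{CS1}). We use the following notations.
\begin{itemize}
\item $K(x)=C_{3,s}|x|^{-3-2s}$ is the kernel of $\Ds$, and $\angles{x}=\sqrt{1+|x|^2}$.
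\item $\gamma=\frac{2}{2s+1}$ and $\kappa=1-\gamma$. Note that $0<\kappa<\min\{\frac13,2s-1\}$.
\item $Z=\{|u|\leq\frac9{10}\}$ and $D(x)=\dist(x,Z)$. We have $f'(u)\geq1$ outside $Z$, and $f'(u)\geq-1$ everywhere.
\item $\rho=|\nabla u|$, $x=(x',x_3)$ and $\nabla'=(\p_1,\p_2)$.
\item In integrals involving two points $x,\tilde x$, we write $a=a(x)$, $\tilde a=a(\tilde x)$ and $K=K(x-\tilde x)$.
\item $\cA_M(r)=\{r/M\leq|x|\leq Mr\}$.
\item The constants implied by $\lesssim$ may depend on $u$, $s$ and fixed parameters such as $M$, but not on the scale or on the index of a sequence.
\end{itemize}
For a $3\times3$ matrix $T$ and $a=T\nabla u$, we set
\[
\Theta_T(x)=\int_{\R^3}\left(|a||\tilde a|-a\cdot\tilde a\right)K\,d\tilde x\geq0,
\qquad \Theta=\Theta_{\mathrm{Id}} .
\]
The function $\Theta$ measures both the curvature of the level sets and the interaction between different sheets. It is bounded, since $|a||\tilde a|-a\cdot\tilde a\leq\frac12|a-\tilde a|^2$.

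\subsection{The interface and its ends}

\begin{prop}[Finite total curvature]\label{prop:curv}
We have $\int_{\R^3}\Theta<\infty$. If $|x_k|\to\infty$, then a subsequence of $u(x_k+\cdot)$ converges in $C^\infty_\loc$ to $\pm1$ or to a layer.
\end{prop}

The proof is in Section \ref{sec:curv}. Fix a radial function $0\leq\vartheta\in C_c^\infty(B_1)$ with $\int\vartheta=1$. Let $\bar u=\vartheta*u$, and choose a regular value $c_0\in(-\frac12,\frac12)$ of $\bar u$. We define the interface and its normal by
\[
\Sigma=\{\bar u=c_0\},\qquad \nu=\nabla\bar u/|\nabla\bar u| ,
\]
and we let $A$ be its second fundamental form. By Proposition \ref{prop:curv} there is $z_0\in\R$ such that
\begin{equation}\label{eq:local}
u(p+x)-w(\nu(p)\cdot x+z_0)\to0\quad\text{in }C^\infty_\loc,\quad\text{as }p\in\Sigma,\ |p|\to\infty .
\end{equation}
Hence $|\nabla\bar u|\gtrsim1$ and $|A|\lesssim1$ on $\Sigma$. For fixed $L$ and large $|p|$, the set $\Sigma\cap B_L(p)$ is a single, almost flat disc. So, far from the origin, normal coordinates are defined up to distance $L$ from $\Sigma$, with Jacobian $1+o(1)$. Proposition \ref{prop:curv} also shows that, outside a compact set, $Z$ and $\Sigma$ lie within a fixed distance of each other.

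\begin{prop}[The ends]\label{prop:ends}
Outside a compact set, $\Sigma$ is a disjoint union of $N\geq0$ annular ends $\Sigma_1,\dots,\Sigma_N$, and the following hold.
\begin{enumerate}
\item For all $x\in\R^3$ and $\ell\geq1$, we have $\area(\Sigma\cap B_\ell(x))+|Z\cap B_\ell(x)|\lesssim\ell^2$. Moreover, $\area(\Sigma_j\cap B_\ell(p))\geq(1-o(1))\pi\ell^2$ as $p\in\Sigma_j$ tends to infinity, uniformly in $\ell\leq|p|/2$.
\item Each $\Sigma_j$ has a conformal parametrization $X_j$ by the exterior of a disc in $\R^2$, with $|\p_1X_j(\zeta)|\to1$ and $|X_j(\zeta)|/|\zeta|\to1$ as $|\zeta|\to\infty$.
\item If $r_k\to\infty$, then along a subsequence the maps $Y_j^k(\zeta)=r_k^{-1}X_j(r_k\zeta)$ converge in $W^{2,2}_\loc(\R^2\setminus\{0\})$ to linear isometries $O_j$. All the $O_j$ have the same image.
\item There is $\Lambda_0>1$ with the following property. If $|x|$ is large, $1\leq\ell\leq|x|/(4\Lambda_0)$, and $B_\ell(x)$ meets two different ends, then
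\[
\int_{B_{\Lambda_0\ell}(x)}\Theta\gtrsim\ell^{1-2s}.
\]
\end{enumerate}
\end{prop}

This is proved in Section \ref{sec:ends}.

\subsection{The excess and the reduced equation}

Suppose $N\geq1$. For large $r$ and $|e|=1$, we define the excess by
\[
E(r,e)^2=\frac1{r^2}\int_{\Sigma\cap\cA_2(r)}\left(|\nu\wedge e|^2+\frac{(x\cdot e)^2}{r^2}\right),
\qquad E(r)=\min_{|e|=1}E(r,e).
\]
Note that $|\nu\wedge e|=|\nabla_\Sigma(x\cdot e)|$. By Proposition \ref{prop:ends}(3), $E(r)\to0$ as $r\to\infty$. We call a sequence $(r_k,\mu_k,e_k)$ \emph{admissible} if
\[
r_k\to\infty,\qquad\mu_k\to0,\qquad\mu_k\gtrsim r_k^{-\kappa},\qquad
\limsup_{k\to\infty}\frac{E(\lambda r_k,e_k)}{\mu_k}<\infty\ \text{ for every }\lambda>0 .
\]
For each $k$ we rotate the coordinates so that $e_k=e_3$. Then the limits $O_j$ map onto $\{x_3=0\}$. The normalized heights of the ends are
\[
g_j^k=\mu_k^{-1}\,Y_j^k\cdot e_3 .
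\]

\begin{prop}[Compactness]\label{prop:compact}
For an admissible sequence, a subsequence of $g_j^k$ converges to a function $g_j$ in $W^{1,m}_\loc(\R^2\setminus\{0\})$ for every $m<\infty$, and hence locally uniformly. Moreover, for every $M$,
\begin{equation}\label{eq:tilt}
\int_{\cA_M(r_k)}|\nabla'u|\lesssim\mu_kr_k^2 .
\end{equation}
\end{prop}

\begin{prop}[The reduced equation]\label{prop:reduced}
Each $g_j$ is harmonic in $\R^2\setminus\{0\}$.
\end{prop}

These two results are proved in Sections \ref{sec:compact} and \ref{sec:reduced}. In Section \ref{sec:decay} we deduce the next one.

\begin{prop}[Asymptotic flatness]\label{prop:decay}
If $N\geq1$, there is a unit vector $e$ such that
\[
|x\cdot e|=o(|x|^\gamma)\quad\text{and}\quad\nu(x)\wedge e\to0,\qquad\text{as }x\in\Sigma,\ |x|\to\infty .
\]
\end{prop}

Together with Proposition \ref{prop:ends}(4), this excludes $N\geq2$. The cases $N=0$ and $N=1$ give the constants and the layers; see Section \ref{sec:rigid}.

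\section{Computation of the total curvature}\label{sec:curv}

Let $\cG$ be the Green function of $\Ds+1$. It is positive, has integral one, and satisfies
\[
\cG(x)\lesssim\min\{|x|^{2s-3},|x|^{-3-2s}\};
\]
see \cite[Lemma C.1]{FLS}. If $v$ and $g$ are bounded and $\Ds v+v\leq g$ in the sense of distributions, then $v\leq\cG*g$.

\begin{lem}[Decay away from the interface]\label{lem:tails}
For every matrix $T$,
\begin{equation}\label{eq:green}
|T\nabla u|\leq2\,\cG*\left(|T\nabla u|\one_Z\right),\qquad
1\mp u\lesssim\cG*\one_{\{\pm u\leq9/10\}},\qquad
|D^2u|\lesssim\cG*(\one_Z+\rho^2).
\end{equation}
Consequently,
\begin{equation}\label{eq:tails}
1-|u|+\rho+|D^2u|\lesssim\angles{D}^{-2s},
\qquad\int_{B_R}\rho\lesssim R^2\quad\text{for }R\geq1 .
\end{equation}
\end{lem}

\begin{proof}
The function $a=T\nabla u$ solves $\Ds a+f'(u)a=0$. Kato's inequality gives $\Ds|a|+|a|\leq2|a|\one_Z$, which is the first estimate. The third follows in the same way from $\Ds\p_{ij}u+f'(u)\p_{ij}u=-6u\,\p_iu\,\p_ju$. For the second, note that $v=1-u$ solves $\Ds v+u(1+u)v=0$, and that $u(1+u)\geq1$ where $u>\frac9{10}$. The case of $1+u$ is symmetric.

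The first bound in \eqref{eq:tails} now follows from the decay of $\cG$. By \eqref{eq:growth} we have $|Z\cap B_R|\lesssim R^2$. Hence
\[
\int_{B_R}\rho\lesssim|Z\cap B_{2R}|+R^3\int_{Z\setminus B_{2R}}|x|^{-3-2s}\,dx\lesssim R^2+R^{2-2s}. \qedhere
\]
\end{proof}

A dyadic summation gives the following consequence, for fixed $M$ and $\delta$:
\begin{equation}\label{eq:far}
\int_{|\tilde x-x|>\delta R}(\tilde\rho+\one_Z(\tilde x))K\,d\tilde x\lesssim R^{-1-2s}\quad\text{for }|x|\leq MR,\ R\geq1 .
\end{equation}

In the non-local setting, finite index yields stability far away only up to an error (compare the almost stability of \cite{CFS}). The error turns out to be harmless.

\begin{lem}[Stability inequality]\label{lem:stab}
There are $R_0$ and $C$ such that every Lipschitz function $\varphi$ with compact support outside $B_{R_0}$ satisfies
\begin{equation}\label{eq:almost}
Q(\varphi)\geq-C\left(\int|\varphi|\angles{x}^{-3-2s}\right)^2 .
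\end{equation}
Moreover, for every Lipschitz function $\eta$ with compact support outside $B_{R_0}$, and $a=T\nabla u$,
\begin{equation}\label{eq:SZ}
\int\Theta_T\,\eta^2\leq\frac12\iint|a||\tilde a|(\eta-\tilde\eta)^2K+C\left(\int|a||\eta|\angles{x}^{-3-2s}\right)^2 .
\end{equation}
\end{lem}

\begin{proof}
By density it suffices to prove \eqref{eq:almost} for smooth $\varphi$. It is clear if $u$ is stable outside a compact set. If the index is finite, let $B$ be the bilinear form of $Q$. Choose a basis $\varphi_1,\dots,\varphi_I$ of a negative subspace of maximal dimension, with $B(\varphi_i,\varphi_j)=-\delta_{ij}$, and put $b_i=B(\varphi,\varphi_i)$. The function $\varphi+\sum b_i\varphi_i$ is $B$-orthogonal to this subspace. By maximality,
\[
0\leq Q\Big(\varphi+\sum b_i\varphi_i\Big)=Q(\varphi)+\sum b_i^2 .
\]
Since $|\Ds\varphi_i+f'(u)\varphi_i|\lesssim\angles{x}^{-3-2s}$, we obtain \eqref{eq:almost}.

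Next, test $\Ds a+f'(u)a=0$ with $a\eta^2$ and subtract the result from $Q(|a|\eta)$. This gives
\begin{align*}
Q(|a|\eta)
&=\frac12\iint\left[a\cdot\tilde a\,(\eta^2+\tilde\eta^2)-2|a||\tilde a|\eta\tilde\eta\right]K\\
&=\frac12\iint|a||\tilde a|(\eta-\tilde\eta)^2K-\int\Theta_T\,\eta^2 ,
\end{align*}
and \eqref{eq:SZ} follows from \eqref{eq:almost}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:curv}]
Let $G(R)=\int_{B_R}\Theta$, so that $G(R)\lesssim R^3$. For large $R$ we apply \eqref{eq:SZ} with $T=\mathrm{Id}$ and $\eta=\eta_0\eta_R$. Here $\eta_0$ is a fixed cut-off which vanishes near $\overline{B}_{R_0}$ and equals $1$ outside $B_{R_0+1}$, and
\[
\eta_R=\min\{1,(2-|x|/R)_+\}.
\]
We have $(\eta-\tilde\eta)^2\leq2(\eta_0-\tilde\eta_0)^2+2(\eta_R-\tilde\eta_R)^2$. The term with $\eta_0$ and the last term of \eqref{eq:SZ} are bounded independently of $R$. Therefore
\[
G(R)\leq C+\iint\rho\tilde\rho\,(\eta_R-\tilde\eta_R)^2K .
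\]

Let $\delta=\frac1{20}$. By \eqref{eq:tails} and \eqref{eq:far}, the pairs with $|x-\tilde x|>\delta R$ contribute $O(R^{1-2s})$. For the other pairs, put
\[
J_R(x)=|x|^2K(x)\,\chi_0\left(\frac{|x|}{2\delta R}\right),
\]
where $\chi_0:[0,\infty)\to[0,1]$ is smooth, equals $1$ on $[0,\frac12]$ and vanishes on $[1,\infty)$. Adding and subtracting $\nabla u(x)\cdot\nabla u(\tilde x)$, we bound their contribution by
\[
\frac1{R^2}\int_{B_{3R}}\rho\,(J_R*\rho)\leq4\delta^2G(3R)+\frac1{R^2}\int_{B_{3R}}\nabla u\cdot(J_R*\nabla u).
\]
The kernel $J_R$ is integrable near the origin. Also $|\nabla J_R|\lesssim|x|^{-2-2s}$, which is integrable at infinity because $s>\frac12$. Integrating by parts away from the origin, we get $|J_R*\nabla u|\lesssim1$ uniformly in $R$. By \eqref{eq:tails}, we arrive at
\[
G(R)\leq\tfrac1{100}G(3R)+C .
\]
Since $G(3^jR)\lesssim27^jR^3$, iteration shows that $G$ is bounded.

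Now let $|x_k|\to\infty$ and $u(x_k+\cdot)\to v$ in $C^\infty_\loc$. Then $v$ solves \eqref{eq:AC}, and it is stable by \eqref{eq:almost}. By Fatou's lemma, $|\nabla v(x)||\nabla v(\tilde x)|=\nabla v(x)\cdot\nabla v(\tilde x)$ for all $x$ and $\tilde x$. So $v$ is a non-decreasing function of $e\cdot x$ for some $e$. Its limits at $\pm\infty$ are stable constant solutions, and $0$ is unstable. Hence $v\equiv\pm1$ or $v$ is a layer.
\end{proof}

\section{Geometry of the ends}\label{sec:ends}

We use two results on surfaces with square integrable curvature. The first is Simon's monotonicity inequality \cite[\S1]{Si}. If $S$ is a properly embedded surface without boundary in $B_R(x)$, then for $0<\ell\leq R$ and $\delta\in(0,1)$,
\begin{equation}\label{eq:simon}
\frac{\area(S\cap B_\ell(x))}{\ell^2}\leq(1+\delta)\frac{\area(S\cap B_R(x))}{R^2}+C_\delta\int_{S\cap B_R(x)}|A|^2 .
\end{equation}

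The second is due to Huber, and to M\"uller and \v Sver\'ak \cite[\S4.2]{MS}. A complete, connected, orientable surface in $\R^3$ with $\int|A|^2<\infty$ has finitely many ends. Each end has a conformal parametrization $X$ by the exterior of a disc such that, for some integer $d\geq1$ and after a dilation of the parameter,
\begin{equation}\label{eq:MS}
|\p_1X(\zeta)|=(1+o(1))|\zeta|^{d-1},\qquad|X(\zeta)|=(1+o(1))\frac{|\zeta|^d}{d}\qquad\text{as }|\zeta|\to\infty .
\end{equation}

We also need an elementary intersection principle.
\begin{enumerate}
\item[(I)] \emph{Suppose two sequences of continuous maps converge, locally uniformly in $\R^2\setminus\{0\}$, to linear isomorphisms onto two different planes of $\R^3$. Then their images intersect for large $k$.}
\end{enumerate}
Indeed, away from the origin, a small disc in the first plane is crossed transversally by a segment in the second. By degree theory this intersection survives small uniform perturbations.

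\medskip

For $p\in\Sigma$, let
\[
b(p)=\iint(\vartheta+|\nabla\vartheta|)(p-x)\,\vartheta(p-\tilde x)\,|\nabla u(x)\wedge\nabla u(\tilde x)|\,dx\,d\tilde x .
\]
Since $\p_i\nabla\bar u=\p_i\vartheta*\nabla u$, we have $|A|\lesssim\sum_i|\p_i\nabla\bar u\wedge\nabla\bar u|\lesssim b$. Any two vectors satisfy
\begin{equation}\label{eq:wedge}
|a\wedge\tilde a|^2\leq2|a||\tilde a|\left(|a||\tilde a|-a\cdot\tilde a\right).
\end{equation}
Since $K$ is bounded below on bounded sets, the Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:b}
|A(p)|^2\lesssim b(p)^2\lesssim\int_{B_1(p)}\Theta,
\qquad
|\nabla u(x)\wedge\nu(p)|\leq C_L\,\Theta(x)^{1/2}\quad\text{for }|x-p|\leq L .
\end{equation}

\begin{proof}[Proof of Proposition \ref{prop:ends}]
(1) By \eqref{eq:local}, $\Sigma$ has bounded area in unit balls, and each distant point of $\Sigma$ has a definite volume of $Z$ within a fixed distance. Thus $\area(\Sigma\cap B_R)\lesssim R^2$ by \eqref{eq:growth}, and $\int_\Sigma|A|^2<\infty$ by \eqref{eq:b} and Proposition \ref{prop:curv}. Letting $R\to\infty$ in \eqref{eq:simon} gives the upper area bound. The bound for $Z$ follows by a covering argument.

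Choose $R_1$ so that $\int_{\Sigma\setminus B_{R_1}}|A|^2$ is very small. Only finitely many components of $\Sigma$ meet $\overline B_{R_1}$. Let $S$ be any other component and let $p\in S$. Letting $\ell\to0$ in \eqref{eq:simon}, we get $\area(S\cap B_R(p))\geq R^2$ for all $R$. So there are finitely many such components as well, and $\Sigma$ has finitely many annular ends. Applied to one end, the same argument gives the lower area bound.

\medskip

(2) and (3). Let $X$ parametrize the end $\Sigma_j$ as in \eqref{eq:MS}, and let $Y^k=r_k^{-d}X(r_k\,\cdot)$. These maps are locally bounded in $W^{1,\infty}$. On compact subsets of $\R^2\setminus\{0\}$, both $\Delta Y^k$ and the gradient of the normal tend to zero in $L^2$, because $\int_\Sigma|A|^2<\infty$. So a subsequence converges in $W^{2,2}_\loc$ to a harmonic conformal map $Y$ with constant normal and $|Y|=|\zeta|^d/d$. It follows that $Y=O(\zeta^d)/d$ for a linear isometry $O$, where we identify $\R^2$ with $\mathbb C$.

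We claim that $d=1$. For large $R$, the unbounded component of $\Sigma_j\setminus\overline B_R$ is a closed connected hypersurface of the simply connected set $\R^3\setminus\overline B_R$. Hence it bounds an open set there. After rescaling by $r_k^{-d}$, the characteristic functions of this set have a weak limit with values in $[0,1]$. By the divergence theorem, this limit jumps by $d$ across the plane $O(\R^2)$. So $d=1$.

Different ends are disjoint, so their limit planes coincide by (I).

\medskip

(4) Choose $L$ with $w(z_0+L)-w(z_0-L)>1.9$. Then choose $\Lambda_0\geq100(L+1)$, and let $R=\Lambda_0\ell$ and $B=B_R(x)$. By (1), each of the two ends has area at least $0.95\,\pi R^2$ in $B_{R-L}(x)$. Integrating along normal segments and using \eqref{eq:local}, we get $\int_B\rho\geq3\pi R^2$. On the other hand, $|u|\leq1$ and the divergence theorem give $|\int_B\nabla u|\leq2\pi R^2$. Hence
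\[
\int_B\Theta\gtrsim R^{-3-2s}\left[\Big(\int_B\rho\Big)^2-\Big|\int_B\nabla u\Big|^2\right]\gtrsim R^{1-2s}. \qedhere
\]
\end{proof}

\section{Compactness: Proof of Proposition \ref{prop:compact}}\label{sec:compact}

We drop the index $k$ from $r$ and $\mu$, and write $\cA_M=\cA_M(r)$. Let
\[
T=\operatorname{diag}(1,1,\mu),\qquad a=T\nabla u .
\]
By admissibility, for every $M$,
\begin{equation}\label{eq:adm}
\int_{\Sigma\cap\cA_M}|T\nu|^2\lesssim\mu^2r^2,\qquad r^{1-2s}=o(\mu),\qquad r^{-1}=o(\mu).
\end{equation}

\begin{lem}\label{lem:T}
For every $M$, we have $\int_{\cA_M}|a|\lesssim\mu r^2$ and $\int_{\cA_M}\Theta_T\lesssim\mu^2$.
\end{lem}

We first deduce the proposition, and then prove the lemma.

\begin{proof}[Proof of Proposition \ref{prop:compact}]
The bound \eqref{eq:tilt} is contained in Lemma \ref{lem:T}. On $\Sigma$, define
\[
q=\frac{\vartheta*|a|}{\vartheta*\rho}\geq\mu,
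\qquad
\beta(p)=\frac1\mu\Big(\int_{B_1(p)}\Theta_T\Big)^{1/2}.
\]
The denominator $\vartheta*\rho$ is bounded above and below on $\Sigma$. By Lemma \ref{lem:T},
\[
\int_{\Sigma\cap\cA_M}\beta^2\lesssim1 .
\]

The singular values of $T$ acting on bivectors are $1,\mu,\mu$. So $\mu|\nabla u(x)\wedge\nabla u(\tilde x)|\leq|a\wedge\tilde a|$. We use \eqref{eq:wedge}, the Cauchy--Schwarz inequality, and the bound $(\vartheta+|\nabla\vartheta|)^2\lesssim\vartheta$, which holds for every non-negative function in $C_c^2$. This gives
\[
b\lesssim\beta\,(\vartheta*|a|)\lesssim\beta q .
\]
Next,
\[
\nabla q(p)=\frac1{(\vartheta*\rho)^2}\iint\nabla\vartheta(p-x)\,\vartheta(p-\tilde x)\left(|a|\tilde\rho-|\tilde a|\rho\right)dx\,d\tilde x .
\]
For unit vectors $v,\tilde v$ we have $\big||Tv|-|T\tilde v|\big|\leq\min_\pm|v\pm\tilde v|\leq\sqrt2\,|v\wedge\tilde v|$. Thus $|\nabla q|\lesssim b$, and we have shown that
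\begin{equation}\label{eq:key}
|\nabla\log q|\lesssim\beta,\qquad|A|\lesssim\beta q\qquad\text{on }\Sigma .
\end{equation}
Also $|a(x)|\leq\rho(x)|T\nu(p)|+|\nabla u(x)\wedge\nu(p)|$, so that $q\lesssim|T\nu|+b$. By \eqref{eq:b} and \eqref{eq:adm},
\[
\int_{\Sigma\cap\cA_M}q^2\lesssim\mu^2r^2+1\lesssim\mu^2r^2 .
\]

Now regard $q$, $\beta$ and $A$ as functions of $\zeta$ through the map $X_j(r\zeta)$. On compact subsets of $\R^2\setminus\{0\}$, the functions $r\beta$ and $q/\mu\geq1$ are bounded in $L^2$. By \eqref{eq:key}, $\log(q/\mu)$ is bounded in $W^{1,2}_\loc$. The Moser--Trudinger inequality then shows that $q/\mu$ is bounded in $L^m_\loc$ for every $m<\infty$. Since $X_j$ is conformal,
\[
|\Delta g_j^k|\lesssim\frac{r|A|}{\mu}\lesssim(r\beta)\,\frac q\mu .
\]
The right hand side is bounded in $L^m_\loc$ for every $m<2$. By admissibility, $g_j^k$ is bounded in $L^2_\loc$. Hence $g_j^k$ is bounded in $W^{2,m}_\loc$ for every $m<2$, and the Rellich--Kondrachov theorem concludes the proof.
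\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:T}]
Let $a_0=|a|\one_{Z\cap\cA_{8M}}$. For $x\in Z\cap\cA_{8M}$ and $p\in\Sigma$ within a fixed distance of $x$, \eqref{eq:b} gives $|a(x)|\lesssim|T\nu(p)|+\Theta(x)^{1/2}$. We average over such $p$ and use \eqref{eq:adm} to obtain
\[
\int a_0^2\lesssim\mu^2r^2,\qquad\text{and hence}\qquad\int a_0\lesssim\mu r^2 .
\]
By \eqref{eq:green} and \eqref{eq:far},
\begin{equation}\label{eq:split}
|a|\leq2\,\cG*a_0+Cr^{-1-2s}\quad\text{in }\cA_{4M}.
\end{equation}
This gives $\int_{\cA_{4M}}|a|\lesssim\mu r^2+r^{2-2s}\lesssim\mu r^2$.

We now apply \eqref{eq:SZ} with a cut-off $\eta$ that equals $1$ on $\cA_M$, is supported in $\cA_{2M}$, and satisfies $|\nabla\eta|\lesssim1/r$. The last term of \eqref{eq:SZ} is $O(\mu^2r^{-2-4s})$. By \eqref{eq:far}, the pairs with one point outside $\cA_{4M}$ contribute $O(\mu r^{1-2s})=O(\mu^2)$.

With $J(x)=|x|^{-1-2s}$, the other pairs contribute at most
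\[
\frac C{r^2}\iint_{\cA_{4M}\times\cA_{4M}}|a||\tilde a|\,J(x-\tilde x)
\lesssim\frac1{r^2}\int a_0\,(\cG*J*\cG*a_0)+\mu r^{1-4s},
\]
where we used \eqref{eq:split}. Since $\cG$ is integrable and $\cG(x)\lesssim|x|^{-3}$, we have $\cG*J\lesssim J$. Since $2<1+2s<3$, Proposition \ref{prop:ends}(1) gives
\[
\sup_x\int_ZJ(x-\tilde x)\,d\tilde x<\infty .
\]
By Schur's test, the first term on the right is $O(r^{-2}\int a_0^2)=O(\mu^2)$. The second is $O(\mu^2)$ by \eqref{eq:adm}.
\end{proof}

\section{The reduced equation}\label{sec:reduced}

\subsection{The stress tensor}

Let $U(\cdot,t)=P_t*u$ be the Caffarelli--Silvestre extension \cite{CaS}, where
\[
P_t(x)=c_st^{2s}(t^2+|x|^2)^{-\frac{3+2s}2}.
\]
It satisfies $\operatorname{div}(t^{1-2s}\nabla U)=0$, and $t^{1-2s}U_t\to d_sf(u)$ as $t\to0$ for a constant $d_s>0$. For $i,l\in\{1,2,3\}$ we write $U_i=\p_{x_i}U$ and define
\[
S_{il}(x)=\int_0^\infty t^{1-2s}\left(U_iU_l-\tfrac12\delta_{il}|\nabla_{x,t}U|^2\right)dt-d_sW(u)\,\delta_{il}.
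\]

\begin{lem}\label{lem:stress}
We have $\sum_l\p_lS_{il}=0$. Moreover,
\[
|S|\lesssim\angles{D}^{-2s},\qquad|\nabla_xU|\lesssim(1+t+D)^{-1}.
\]
\end{lem}

\begin{proof}
Suppose $\varphi$ is bounded in $C^2$, and let $\Phi$ be its extension. Then
\[
|\nabla_x\Phi|\lesssim\|\varphi\|_{C^2}\min\{1,t^{-1}\},\qquad|\Phi_t|\lesssim\|\varphi\|_{C^2}\min\{t^{2s-1},t^{-1}\}.
\]
So the integral defining $S$ converges and may be differentiated, and both bounds hold where $D\leq2$. The equation for $U$ gives
\[
\sum_l\p_lS_{il}=-\int_0^\infty\p_t\left(t^{1-2s}U_tU_i\right)dt-d_sf(u)\,\p_iu=0 .
\]

Let $D=D(x)>2$, and say $u(x)>0$. Write $u-1=\varphi_1+\varphi_2$, using a smooth cut-off such that $\varphi_1$ is supported in $B_{D/2}(x)$ and $\varphi_2$ vanishes in $B_{D/4}(x)$. By \eqref{eq:tails}, $\|\varphi_1\|_{C^2}\lesssim D^{-2s}$, and the estimates above apply to $\varphi_1$. For the bounded function $\varphi_2$ we differentiate $P_t$ directly. At the point $(x,t)$, its extension satisfies
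\[
|\nabla_x\Phi_2|\lesssim(t+D)^{-1},\qquad|\p_t\Phi_2|\lesssim t^{2s-1}(t+D)^{-2s}.
\]
Also $|\nabla_xU|\lesssim t^{-1}$ always, and $W(u)\lesssim D^{-4s}$. Both bounds follow.
\end{proof}

\subsection{Proof of Proposition \ref{prop:reduced}}

We keep the conventions of Section \ref{sec:compact}. Fix $j$ and $\psi\in C_c^\infty(\R^2\setminus\{0\})$, and let $\psi_r(x)=\psi(x'/r)$. Let
\[
\cC=\{x:\ x'/r\in\supp\psi,\ |x_3|\leq r\},
\]
and choose $M\geq2$ such that $\cC\subset\cA_M$. By Proposition \ref{prop:ends}(3), $\Sigma\cap\cA_{2M}$ lies within distance $o(r)$ of the plane $\{x_3=0\}$. To isolate the end $\Sigma_j$, we define
\[
h=\dist(\cdot,\Sigma_j),\qquad
h^*=\min\Big\{\dist\Big(\cdot,\bigcup_{i\neq j}\Sigma_i\Big),\ \frac{r}{100\Lambda_0M}\Big\},\qquad
\chi=\chi_0(h/h^*),
\]
where $\chi_0$ is as in Section \ref{sec:curv}. Then $\chi$ is Lipschitz in $\cC$ and vanishes near $|x_3|=r$. By \eqref{eq:local}, the distance between different ends in $\cA_{2M}$ tends to infinity. So, for fixed $L$ and large $k$, $\chi$ equals $1$ within distance $L$ of $\Sigma_j$, and vanishes within distance $L$ of the other ends.

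Since $S$ is divergence free and $\p_3\psi_r=0$,
\begin{equation}\label{eq:flux}
\sum_{i=1}^2\int_\cC\chi\,S_{3i}\,\p_i\psi_r=-\sum_{l=1}^3\int_\cC\psi_r\,S_{3l}\,\p_l\chi .
\end{equation}

\medskip
\noindent\emph{Step 1. The right hand side of \eqref{eq:flux} is $o(\mu r)$.}
Where $\nabla\chi\neq0$, we have $h^*/2\leq h\leq h^*$. There $h=\dist(\cdot,\Sigma)$ is large, and $|\nabla\chi|\lesssim1/h$. By Lemma \ref{lem:stress}, the integrand is $O(h^{-1-2s})$.

For dyadic $\ell$, cover the set $\cC\cap\{\nabla\chi\neq0,\ \ell\leq h<2\ell\}$ by $n_\ell$ balls of radius $\ell$, whose centers lie in this set and are $\ell$-separated. Each concentric ball of radius $3\ell$ contains an area $\gtrsim\ell^2$ of $\Sigma_j$. Hence $n_\ell\lesssim r^2/\ell^2$.

Except for a bounded number of values of $\ell$ comparable to $r$, the function $h^*$ at the centers is the distance to the other ends. Then each concentric ball of radius $4\ell$ meets two ends, and Proposition \ref{prop:ends}(4) gives
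\[
n_\ell\lesssim\varepsilon_r\,\ell^{2s-1},\qquad\text{where}\quad\varepsilon_r=\int_{|x|>r/(2M)}\Theta\to0 .
\]
The right hand side of \eqref{eq:flux} is therefore bounded by a constant times
\[
\sum_\ell n_\ell\,\ell^{2-2s}
\lesssim\sum_\ell\min\{\varepsilon_r\ell,\ r^2\ell^{-2s}\}+r^{2-2s}
\lesssim\varepsilon_r^{\frac{2s}{2s+1}}r^\gamma+r^{2-2s}.
\]
This is $o(\mu r)$, because $r^\gamma\lesssim\mu r$ and $r^{1-2s}=o(\mu)$.

\medskip
\noindent\emph{Step 2. The left hand side of \eqref{eq:flux}.}
Let $V(z,t)$ be the extension of $w(z+z_0)$, and set
\[
\tau=\int_0^\infty\!\!\int_\R t^{1-2s}V_z^2\,dz\,dt .
\]
We have $0<\tau<\infty$, since $0<V_z\lesssim(1+t)^{-1}$ and $\int_\R V_z\,dz=2$. We claim that, for $i=1,2$,
\begin{equation}\label{eq:main}
\int_\cC\chi\,S_{3i}\,\p_i\psi_r=\tau\int_{\Sigma_j\cap\cC}\nu_3\nu_i\,\p_i\psi_r+o(\mu r).
\end{equation}
Recall that $S_{3i}=\int_0^\infty t^{1-2s}U_3U_i\,dt$ and $|\nabla\psi_r|\lesssim1/r$. So an error of size $o(\mu r^2)$ for $S_{3i}$ in $L^1(\cC)$ is acceptable.

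Let $\hat U_i=P_t*(\p_iu\,\one_{\cA_{2M}})$. By \eqref{eq:tails}, we have $|U_i-\hat U_i|\lesssim t^{2s}(t+r)^{-1-2s}$ in $\cC$. Since $|U_3|\lesssim1/t$, replacing $U_i$ by $\hat U_i$ changes $S_{3i}$ by $O(r^{-2s})$. In $L^1(\cC)$ this is $O(r^{3-2s})=o(\mu r^2)$. By \eqref{eq:tilt},
\[
\|\hat U_i(\cdot,t)\|_{L^1}\lesssim\mu r^2\quad\text{for all }t>0 .
\]

Fix a large $L$. Where $t>L$ or $\dist(x,\Sigma)>L$, Lemma \ref{lem:stress} gives $|U_3|\lesssim(L+t)^{-1}$. The contribution of this region to the $L^1$ norm is at most
\[
C\mu r^2\int_0^\infty\frac{t^{1-2s}}{L+t}\,dt\leq CL^{1-2s}\mu r^2 .
\]

In the remaining region, $t\leq L$. Where $\chi\neq0$, we also have $\chi=1$ and $x=p+z\nu(p)$, with $p\in\Sigma_j$ and $|z|\leq L$. By \eqref{eq:local},
\[
U_3(x,t)=\nu_3(p)V_z(z,t)+o(1),\qquad\p_i\psi_r(x)=\p_i\psi_r(p)+o(1/r).
\]
We split the convolution defining $\hat U_i$ at a distance $L'>L$. By \eqref{eq:tilt}, the part with $|\tilde x-x|>L'$ has $L^1$ norm $O((L/L')^{2s}\mu r^2)$. For $|\tilde x-x|\leq L'$, \eqref{eq:b} and \eqref{eq:local} give
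\[
\p_iu(\tilde x)=\nu_i(p)\left[w'\big(\nu(p)\cdot(\tilde x-p)+z_0\big)+o(1)\right]+O\big(C_{L'}\Theta(\tilde x)^{1/2}\big).
\]
The integral of $\Theta^{1/2}$ over a neighborhood of fixed width of $\Sigma\cap\cA_{2M}$ is $O(r)=o(\mu r^2)$, by the Cauchy--Schwarz inequality. Also $\int_{\Sigma\cap\cA_{2M}}|\nu_i|\lesssim\mu r^2$. Thus, in this region,
\[
\hat U_i(x,t)=\nu_i(p)V_z(z,t)
\]
up to an error whose $L^1$ norm in $x$ is at most $(C_L(L')^{-2s}+o(1))\mu r^2$, uniformly in $t\leq L$.

We multiply by $t^{1-2s}U_3\,\p_i\psi_r$ and integrate in normal coordinates. Letting $k\to\infty$, then $L'\to\infty$, and finally $L\to\infty$, we obtain \eqref{eq:main}.

\medskip
\noindent\emph{Step 3. Conclusion.}
Since $\p_3\psi_r=0$, we have $\nabla_\Sigma x_3\cdot\nabla_\Sigma\psi_r=-\nu_3\,\nu\cdot\nabla\psi_r$. Steps 1 and 2, and the conformal invariance of the Dirichlet integral, give
\[
\int\nabla g_j^k\cdot\nabla\big[\psi\big((Y_j^k)'\big)\big]\,d\zeta
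=\frac1{\mu r}\int_{\Sigma_j\cap\cC}\nabla_\Sigma x_3\cdot\nabla_\Sigma\psi_r\to0 .
\]
The first integral is taken over a fixed compact annulus, on which $g_j^k\to g_j$ and $Y_j^k\to O_j$ in $W^{1,2}$. Hence $\int\nabla g_j\cdot\nabla(\psi\circ O_j)=0$ for every $\psi$, and $g_j$ is harmonic. \qed

\section{Decay of the excess: Proof of Proposition \ref{prop:decay}}\label{sec:decay}

Fix a large $R_2$. For $r\geq R_2$, let $e(r)$ be a minimizer in the definition of $E(r)$. If $r\leq r'\leq2r$, then $\Sigma\cap\cA_2(r)\cap\cA_2(r')$ has area $\gtrsim r^2$. Comparing both directions with $\nu$ on this set, we get
\begin{equation}\label{eq:drift}
\min_\pm|e(r)\pm e(r')|\lesssim E(r)+E(r').
\end{equation}
We also have $|E(r,e)-E(r,e')|\lesssim|e-e'|$.

\medskip
\noindent\emph{Step 1. $E(r)=o(r^{-\kappa})$.}
Suppose instead that $E(t_k)\gtrsim t_k^{-\kappa}$ for a sequence $t_k\to\infty$. Put
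\[
\omega_k(r)=\min\{r/t_k,\ t_k/r\}^{1/2}.
\]
Since $E$ is bounded, we can choose $r_k\geq R_2$ at which $E\omega_k$ is at least half of its supremum. Let $\mu_k=E(r_k)$ and $e_k=e(r_k)$. Comparing with $r=t_k$, we find $\mu_k\gtrsim t_k^{-\kappa}/\omega_k(r_k)$. Because $\kappa<\frac12$, this implies $r_k\to\infty$ and $\mu_k\gtrsim r_k^{-\kappa}$. In particular $\mu_k\to0$.

Comparing with $r=\lambda r_k$, we find $E(\lambda r_k)\leq2\mu_k\max\{\lambda,1/\lambda\}^{1/2}$. Summing \eqref{eq:drift} over the intermediate dyadic scales, we obtain
\[
\limsup_{k\to\infty}\frac{E(\lambda r_k,e_k)}{\mu_k}\leq C\max\{\lambda,1/\lambda\}^{1/2},
\]
with $C$ independent of $\lambda$. So the sequence is admissible.

By Propositions \ref{prop:compact} and \ref{prop:reduced}, the limits $g_j$ are harmonic in $\R^2\setminus\{0\}$. The last estimate and the mean value property give
\[
|g_j(\zeta)|\lesssim|\zeta|^{1/2}+|\zeta|^{3/2}.
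\]
Thus the singularity at the origin is removable and $g_j$ is linear. We write $g_j=v_j\cdot O_j(\zeta)$ with $v_j\perp e_3$.

The maps $((Y_j^k)',g_j^k)$ have pairwise disjoint images, since they are obtained from the ends by one invertible linear map. They converge locally uniformly to linear maps onto the planes $\{x_3=v_j\cdot x'\}$. By (I), all the $v_j$ are equal to one vector $v$.

Let $\hat e_k$ be the unit vector in the direction of $e_3-\mu_kv$. Then
\[
\mu_k^{-1}\,Y_j^k\cdot\hat e_k=(1+o(1))\,(g_j^k-v\cdot Y_j^k)\to0\quad\text{in }W^{1,2}_\loc(\R^2\setminus\{0\}).
\]
Hence $\mu_k=E(r_k)\leq E(r_k,\hat e_k)=o(\mu_k)$, which is a contradiction.

\medskip
\noindent\emph{Step 2. Pointwise bounds.}
By Step 1 and \eqref{eq:drift}, the lines spanned by $e(r)$ converge to the line spanned by a unit vector $e$, and $E(r,e)=o(r^{-\kappa})$. So, for every sequence $r_k\to\infty$, the sequence $(r_k,r_k^{-\kappa},e)$ is admissible, and the limits $g_j$ vanish. The uniform convergence in Proposition \ref{prop:compact} gives $|x\cdot e|=o(|x|^\gamma)$ on $\Sigma$. The convergence in $W^{1,m}_\loc$ gives
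\[
\int_{\Sigma\cap\cA_2(r_k)}|\nu\wedge e|^m\lesssim r_k^{2-\kappa m},
\]
which tends to zero for $m>2/\kappa$. Since $\Sigma$ has bounded curvature, it follows that $\nu\wedge e\to0$ at infinity. \qed

\section{Rigidity of the solution}\label{sec:rigid}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We distinguish three cases according to the number of ends. When $N\geq1$, we assume that $e=e_3$ in Proposition \ref{prop:decay}. By Proposition \ref{prop:ends}(3), the maps $(Y_j^k)'$ converge locally uniformly to isometries of the plane. Near infinity, the projection of $\Sigma_j$ onto $\{x_3=0\}$ is thus a proper local diffeomorphism of degree $\pm1$. So each end is, outside a compact set, the graph of a function $F_j$ over the exterior of a disc, with
\[
F_j=o(|x'|^\gamma),\qquad\nabla F_j\to0 .
\]

\medskip
\noindent\emph{Case $N\geq2$.}
Let $r$ be large and $\ell=r^\gamma$. Every ball $B_\ell(x)$ with $x_3=0$ and $r\leq|x|\leq2r$ meets two ends. We can choose $\gtrsim(r/\ell)^2$ such points for which the balls $B_{\Lambda_0\ell}(x)$ are disjoint. By Proposition \ref{prop:ends}(4),
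\[
\int_{|x|>r/2}\Theta\gtrsim\frac{r^2}{\ell^2}\,\ell^{1-2s}=r^{2-\gamma(1+2s)}=1 .
\]
This contradicts Proposition \ref{prop:curv}.

\medskip
\noindent\emph{Case $N=0$.}
Here $Z$ is bounded, and we may assume that $u>\frac9{10}$ outside a ball. By \eqref{eq:green}, the function $v=1-u$ and its first two derivatives are $O(\angles{x}^{-3-2s})$. We may therefore multiply the equation by $x\cdot\nabla v$ and integrate. This gives the Pohozaev identity
\[
\frac{3-2s}2\int v\Ds v+3\int W(u)=0 .
\]
Both terms are non-negative, so $u\equiv1$.

\medskip
\noindent\emph{Case $N=1$.}
We use the sliding method over a cone of directions, in the spirit of \cite{BHM}. After a reflection, $\nu\to e_3$ at infinity. Extend $F_1$ to a Lipschitz function $F$ on $\R^2$, and let $z(x)=x_3-F(x')$. The set $Z$ is contained in $\{|z|\leq C_1\}$ for some $C_1$. By \eqref{eq:local} and connectedness, $u>\frac9{10}$ where $z>C_1$, and $u<-\frac9{10}$ where $z<-C_1$.

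Fix a unit vector $\xi$ with $\xi_3>0$. Since $\nabla F\to0$, there is $C_2$ such that
\begin{equation}\label{eq:slide}
z(x+t\xi)\geq z(x)+\tfrac12t\xi_3-C_2\quad\text{for all }x\in\R^3,\ t\geq0 .
\end{equation}
Let $u^t=u(\cdot+t\xi)$ and $\Omega_t=\{u\geq-\frac9{10},\ u^t\leq\frac9{10}\}$. We claim that
\begin{equation}\label{eq:mp}
u^t\geq u\ \text{ in }\Omega_t\quad\Longrightarrow\quad u^t\geq u\ \text{ in }\R^3 .
\end{equation}
Indeed, at a point outside $\Omega_t$ where $u>u^t$, both values lie above $\frac9{10}$ or both lie below $-\frac9{10}$. So $v=(u-u^t)_+$ satisfies $\Ds v+v\leq0$, and hence $v=0$.

By \eqref{eq:slide}, $\Omega_t$ is empty for large $t$, and $\Omega_t\subset\{|z|\leq C_1+C_2\}$ for all $t\geq0$. Let $t_*$ be the infimum of those $t\geq0$ such that $u^{t'}\geq u$ for all $t'\geq t$. Suppose that $t_*>0$. By \eqref{eq:slide}, $u$ is not periodic in the direction $\xi$. The strong maximum principle then gives $u^{t_*}>u$ everywhere.

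By \eqref{eq:local} and $\nu\to e_3$, there is $R$ such that $\p_\xi u>0$ on the segment $[x,x+t_*\xi]$ whenever $|z(x)|\leq C_1+C_2$ and $|x|\geq R$. Thus $u^t>u$ in $\Omega_t\setminus B_R$ for all $t\in(0,t_*]$. By continuity, $u^t>u$ in $\overline B_R$ for $t$ close to $t_*$. Now \eqref{eq:mp} contradicts the definition of $t_*$.

Hence $t_*=0$, and $\p_\xi u\geq0$ for every $\xi$ with $\xi_3>0$. By continuity the same holds when $\xi_3=0$, so $\nabla'u=0$. Therefore $u$ is a non-decreasing function of $x_3$, and its limits are $\pm1$ by \eqref{eq:tails}. We conclude that $u$ is a layer.
\end{proof}

\end{document}
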